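\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem*{thmnn}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\qq}{\mathbb Q}
\newcommand{\ee}{\mathbb E}
\newcommand{\ff}{\mathbb F}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Gram}{Gram}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{Variation of isogeny factors in families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
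When the Jacobians in a family of curves split up to isogeny, each factor may depend on fewer parameters than the curve does. We show that they cannot all depend on far fewer. For a family of complex curves of genus $g$ with $d$ moduli, the factors satisfy $\sum \dim(A_i)\var(A_i)\geq (g-1)d/36$, and this is optimal up to the constant. We also extend Xiao's bound on constant factors to factors with few moduli, and we show that a family of completely decomposable Jacobians has at most $36$ moduli, whatever its genus. The proof uses a minimum principle for the Hodge bundle, the Hodge index theorem and Okounkov bodies.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}
Fix $g\geq 2$ and an irreducible subvariety $Z$ of dimension $d\geq 1$ in the moduli space $\M_g$ of smooth complex curves. The geometric generic point of $Z$ is a curve over $\overline{\cc(Z)}$, and we write $J$ for its Jacobian. A \emph{splitting} of $J$ is an isogeny
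\[ J\sim A_1\times\dots\times A_m \]
with $\dim A_i>0$. The \emph{variation} $\var(A)$ of an abelian variety $A$ over $\overline{\cc(Z)}$ is its number of moduli, i.e.\ the least transcendence degree over $\cc$ of an algebraically closed subfield over which $A$ is defined. It is an isogeny invariant. Splittings with $\var(A_i)<d$ arise, for instance, from branched covers in which an intermediate curve sees only some of the branch points.

Two classical facts limit how little the factors can vary. Torelli's theorem gives $\sum\var(A_i)\geq d$, and a theorem of Xiao \cite{xiao}, applied to a curve in $Z$, bounds the constant factors.
\begin{thmnn}[Xiao]
The factors with $\var(A_i)=0$ have total dimension at most $(5g+1)/6$.
\end{thmnn}
\noindent Neither fact prevents a family with many moduli from being assembled out of factors with one modulus each. In this paper, we show that no such family exists.

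\paragraph{Variation of isogeny factors.}
Our main result says that the average variation of a factor, weighted by dimension, is at least a fixed fraction of $d$.
\begin{thm}
\label{thm:main}
Every splitting of $J$ satisfies
\[ \sum_{i=1}^m \dim(A_i)\cdot\var(A_i)\;\geq\;\frac{(g-1)\,d}{36}. \]
The inequality is strict if the closure of $Z$ in $\overline{\M}_g$ meets the boundary.
\end{thm}
\noindent The genus can be eliminated from this inequality.
\begin{cor}
\label{cor:simple}
If every simple factor of $J$ has variation at most $N$, then $d\leq 36N+2$.
\end{cor}
The same method extends Xiao's theorem, which is the case $r=0$ of the next statement.
\begin{thm}
\label{thm:xiao}
For $0\leq r<1$, the factors with $\var(A_i)\leq r^2d$ have total dimension at most
\[ \frac{5g+1}{6}+rg. \]
\end{thm}

\paragraph{Completely decomposable Jacobians.}
A Jacobian is \emph{completely decomposable} if it is isogenous to a product of elliptic curves. Ekedahl and Serre \cite{es} gave examples in many genera up to $1297$ and asked whether the genus is bounded. Auffarth \cite{auffarth} recently found an example of genus $1777$. Moonen and Oort \cite[Question 6.7]{mo} asked when such Jacobians move in families, and many families are constructed in \cite{pr}.

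The restrictions in the literature on these families mostly concern special subvarieties of $\mathcal A_g$. Lu and Zuo \cite{lz} exclude the $g$th power of a varying elliptic curve for $g>11$, and a recent preprint of Chen \cite{chen} excludes all special subvarieties of positive dimension for $g\geq 1000$ (see also \cite{clz}). A family of completely decomposable Jacobians need not be special, and these results do not bound its dimension independently of $g$. Theorem \ref{thm:main} does.
\begin{thm}
\label{thm:elliptic}
If every simple factor of $J$ has variation at most one, then $d\leq 36$. In particular, a family of completely decomposable Jacobians has at most $36$ moduli.
\end{thm}

\paragraph{Sharpness.}
Abelian covers of the line give families with $d=2N+2$ for infinitely many $N$ (Proposition \ref{prop:examples}), so Theorem \ref{thm:main} and Corollary \ref{cor:simple} are optimal up to their constants. The first of these is a known four-dimensional family of completely decomposable Jacobians in genus seven \cite{hidalgo}. The best constant in Theorem \ref{thm:elliptic} therefore lies between $4$ and $36$. We do not determine it, and we do not bound the genus.

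\paragraph{Positive currents attached to a factor.}
Xiao's argument starts from the fact that a subbundle of the Hodge bundle has slope at most $\kappa/(2g-2)$, where $\kappa$ is the first kappa class. Write $\lambda_i$ for the Hodge class of $A_i$. If $\kappa-t\lambda_i$ were nef for $t$ comparable to $g/\dim(A_i)$, then Theorem \ref{thm:main} would follow, with some constant, from a volume estimate along the subvarieties where $A_i$ is constant. Nefness can fail at the boundary of $\M_g$, because the one-forms of $A_i$ may concentrate on a small part of a degenerating curve.

We measure this concentration by a Dirichlet energy. We then construct a positive current that plays the role of $\kappa-t\lambda_i$ and whose singularities are bounded by a multiple of the energy. The multiple is \emph{quadratic} in $t$, so the gain exceeds the loss when $t$ is small. Finally, the Hodge index theorem bounds the energies of all the factors at once.

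\paragraph{Outline.}
The remaining sections are arranged as follows.
\begin{enumerate}
\item In Section \ref{sec:families}, we choose a model for $Z$ and attach a Hodge form and a Betti form to each factor.
\item In Section \ref{sec:energy}, we bound the total mass of the Betti forms (Proposition \ref{prop:total}) and relate them to the energy (Proposition \ref{prop:energy}).
\item In Section \ref{sec:minimum}, we construct the positive current described above (Theorem \ref{thm:current}).
\item In Section \ref{sec:fibrations}, we prove a lower bound for the degree of a positive current that is large along the fibers of a morphism (Proposition \ref{prop:fibcurrent}).
\item In Section \ref{sec:variation}, we combine these results to prove the statements above, and in Section \ref{sec:examples} we give examples.
\end{enumerate}

\section{Families of split Jacobians}
\label{sec:families}
In this section, we fix notation and collect standard facts. We keep $Z$ and the splitting of $J$, and set
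\[ n_i=\dim A_i,\qquad N_i=\var(A_i),\qquad k=2g-2,\qquad dd^c=\tfrac{\sqrt{-1}}{2\pi}\partial\overline\partial. \]
We abbreviate plurisubharmonic to psh. For background on moduli of curves see \cite{acg}, and for currents see \cite{demailly:book}.

\paragraph{The base.}
By Poincar\'e reducibility, we may assume that the $A_i$ are abelian subvarieties of $J$ which are pairwise orthogonal for the polarization. After a finite extension of $\cc(Z)$, stable reduction and resolution of singularities provide:
\begin{itemize}
\item a smooth projective variety $B$ of dimension $d$ and a stable curve $\pi:X\to B$ whose moduli map is generically finite onto $\overline Z$;
\item surjective morphisms $f_i:B\to Y_i$ with connected fibers, where $Y_i$ is smooth and projective of dimension $N_i$; and
\item a dense open set $U\subset B$ over which $\pi$ is smooth and each $A_i$ is an abelian subscheme of the relative Jacobian, isomorphic to a pullback under $f_i$.
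\end{itemize}
We shrink $U$ so that its complement is the zero set of a section $s$ of a line bundle, and choose a smooth metric with $|s|\leq 1/3$.

Let $K=c_1(\omega_{X/B})$ and $\kappa=\pi_*(K^2)$, and let $\lambda$ be the first Chern class of the Hodge bundle $\ee=\pi_*\omega_{X/B}$. The class $K$ is nef and $\pi$-ample. The class $\kappa$ comes from an ample class on $\overline{\M}_g$, so it is nef and $\kappa^d>0$. Moreover $12\lambda=\kappa+\delta$, where $\delta$ is the effective boundary divisor \cite[Chapters XIII--XIV]{acg}.

\paragraph{Degrees.}
Fix an ample class $H_0$ on $B$ with a K\"ahler form $\eta_0$, and a rational number $\epsilon>0$. The classes
\[ K_\epsilon=K+\epsilon\,\pi^*H_0 \quad\text{and}\quad H=\pi_*(K_\epsilon^2)=\kappa+2k\epsilon H_0 \]
are ample. Represent them by forms $\Omega$ on $X$ and $\eta$ on $B$ which are multiples of Fubini--Study forms in projective embeddings. For a positive $(1,1)$-current $T$ on $U$ and a divisor class $D$ on $B$, we set
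\[ \deg T=\frac1{H^d}\int_U T\wedge\eta^{d-1} \quad\text{and}\quad \deg D=\frac{D\cdot H^{d-1}}{H^d}. \]
The letter $C$ denotes constants which may depend on these choices but not on a point of $U$.

If $T$ is closed, positive and of finite degree, then its extension by zero $\widetilde T$ is closed on $B$ by the Skoda--El Mir theorem.
\begin{prop}
\label{prop:mass}
Let $T$ be a smooth, closed, semipositive $(1,1)$-form on $U$ of finite degree. Let $u$ be a locally bounded function on $U$ which is bounded above and whose sum with each local potential of $T$ is psh. Then $\deg(T+dd^cu)\leq\deg T$.
\end{prop}
\begin{proof}
If $\phi$ is a local psh potential of $\widetilde T$, then $\phi+u$ is psh on $U$ and locally bounded above on $B$, so it extends as a psh function. Thus $T+dd^cu$ extends to a closed positive current in the class of $\widetilde T$.
\end{proof}

Set $\chi=\pi_*(\Omega^2)$. On $U$, this is the curvature of the metric on the Deligne pairing $\langle K_\epsilon,K_\epsilon\rangle$. That pairing has class $H$, and its metric is continuous on all of $B$ \cite{moriwaki}. Hence
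\begin{equation}
\label{eqn:chi}
\chi=\eta+dd^c\phi_0 \text{ with $\phi_0$ smooth and bounded on $U$,}\qquad\text{and}\qquad \deg\chi\leq 1.
\end{equation}

\paragraph{Area forms.}
There is a continuous metric $\|\cdot\|$ on $\omega_{X/B}$, smooth over $U$, with curvature $\Omega-\epsilon\,\pi^*\eta_0$. For a holomorphic one-form $w$ on a fiber $X_b$, write $|w|^2=\frac{\sqrt{-1}}2w\wedge\overline w$. The metric determines an area form $\rho$ on $X_b$ by $|w|^2=\|w\|^2\rho$. Let $v(b)=\int_{X_b}\rho$.
\begin{prop}
\label{prop:area}
For $b\in U$ and $w\in\ee_b$,
\[ \sup_{X_b}\|w\|^2\leq C\int_{X_b}|w|^2 \quad\text{and}\quad v(b)\leq C\log(1/|s(b)|). \]
\end{prop}
\begin{proof}
Cover $X$ by finitely many relatively compact pieces of charts of two kinds: products with fiber coordinate $z$, and sets $zz'=t(b)$ around nodes. In these charts $\rho$ is comparable to $|dz|^2$ and $|dz/z|^2$ respectively. Using $z$ or $\log z$, every point of $X_b$ is the center of an embedded coordinate disk of fixed radius on which $\rho$ is uniformly comparable to Euclidean area. The mean value inequality gives the first estimate. A chart around a node contributes $O(1+\log(1/|t|))$ to $v$. Since $t$ vanishes only where $s$ does, $|t|\geq C^{-1}|s|^C$, and the second estimate follows.
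\end{proof}

\paragraph{Hodge forms.}
Over $U$, the splitting gives a decomposition $\ee=\bigoplus\ee_i$ which is orthogonal for the Hodge metric $\int|w|^2$. For a tuple $\bw$ of one-forms on $X_b$, let $\Gram(\bw)$ be its Gram determinant in this metric. The \emph{Hodge form} of $A_i$ is
\[ \lambda_i=-dd^c\log\Gram(\bw), \]
where $\bw$ is any local holomorphic frame of $\ee_i$.

Locally on $U$, choose a flat symplectic basis of real homology adapted to the splitting. The period matrix $\tau$ is then block diagonal, with blocks $\tau_i$ of size $n_i$.
\begin{prop}
\label{prop:hodge}
The form $\lambda_i$ is semipositive and restricts to zero on the fibers of $f_i$. Moreover $\sum_i\deg\lambda_i=\deg\lambda$.
\end{prop}
\begin{proof}
We have $\lambda_i=-dd^c\log\det\im\tau_i$, the pullback of the K\"ahler form on Siegel space, and $\tau_i$ is locally constant on the fibers of $f_i$. Now let $\bw$ be a frame of $\ee$ near a point of $B\setminus U$. By Proposition \ref{prop:area}, the psh function $\Psi=-\log\Gram(\bw)$ satisfies
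\[ -C-C\log\log(1/|s|)\leq\Psi\leq C. \]
So $\Psi$ extends as a psh function, and its generic Lelong number along each component of $B\setminus U$ is zero. The currents $dd^c\Psi$ therefore patch to a representative of $\lambda$ with no mass on $B\setminus U$. On $U$ it equals $\sum\lambda_i$.
\end{proof}

\paragraph{Betti forms.}
In the same basis, a point of the relative Jacobian has coordinates $z_i=p_i+\tau_iq_i$, where $p_i,q_i\in\rr^{n_i}$ are defined up to additive constants. The \emph{Betti form} of $A_i$ (cf.\ \cite{mok}) is
\[ \beta_i=dp_i^T\wedge dq_i=\tfrac{\sqrt{-1}}2\,\zeta_i^T\wedge(\im\tau_i)^{-1}\overline{\zeta_i},\qquad\text{where } \zeta_i=dz_i-d\tau_i\,q_i. \]
The first expression shows that $\beta_i$ is closed and globally defined. The second shows that it is semipositive of type $(1,1)$. Locally over $U$, the sum $\beta=\sum\beta_i$ is the curvature of the classical metric on the theta bundle.

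Let $j$ be the map $x\mapsto kx-K_{X_b}$ from $X_U=\pi^{-1}(U)$ to the relative Jacobian, and define
\[ \theta_i=\frac1{kn_i}\,j^*\beta_i \quad\text{and}\quad G_i=\pi_*(\theta_i\wedge\Omega). \]
These forms are smooth, closed and semipositive. If $e_1,\dots,e_{n_i}$ is an orthonormal basis of $\ee_{i,b}$, then
\begin{equation}
\label{eqn:bergman}
\theta_i|_{X_b}=\frac k{n_i}\sum_{l}|e_l|^2.
\end{equation}
In particular, $\theta_i$ and $\Omega$ both have integral $k$ over $X_b$.

\section{Heights and energy}
\label{sec:energy}
In this section, we bound the degrees of the forms $G_i$ and show that $G_i$ controls the difference between $\theta_i$ and $\Omega$ on the fibers. Both facts are forms of the Hodge index theorem on a fibered surface. Related uses of that theorem, for Jacobians with endomorphisms, appear in \cite{zhang:gs}.

\paragraph{Canonical heights.}
We recall the formula for the N\'eron--Tate height over a function field \cite{hriljac,mb}. Let $S\to\Gamma$ be a regular semistable fibration over a smooth projective curve, and let $D$ be a divisor of degree zero on the fibers. Choose a vertical $\qq$-divisor $V$ such that $D+V$ is orthogonal to all vertical divisors. The canonical height of $D$ for the principal polarization is then
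\begin{equation}
\label{eqn:height}
\hat h(D)=-\tfrac12(D+V)^2=-\tfrac12D^2+\tfrac12V^2\leq-\tfrac12D^2.
\end{equation}
\begin{prop}
\label{prop:curve}
Every irreducible curve $\Gamma\subset X$ which meets $X_U$ satisfies
\[ \int_{\Gamma\cap X_U}j^*\beta\leq\left(kg\,K-\tfrac12\pi^*\kappa\right)\cdot\Gamma. \]
\end{prop}
\begin{proof}
Replace $\Gamma$ by its normalization, and let $S\to\Gamma$ be the minimal resolution of the pullback of $X\to B$. It has a tautological section $\sigma$. Its relative canonical class $K'$ is the pullback of $K$, so
\[ K'\cdot\sigma=-\sigma^2=K\cdot\Gamma \quad\text{and}\quad K'^2=\pi^*\kappa\cdot\Gamma. \]
Since $k+2=2g$, the divisor $D=k\sigma-K'$ has $-\frac12D^2=(kgK-\frac12\pi^*\kappa)\cdot\Gamma$. Let $x$ be the section of the relative Jacobian defined by $D$. By Equation \ref{eqn:height}, it suffices to show that $\int x^*\beta\leq\hat h(D)$.

Choose a projective model of the Jacobian over $\Gamma$ and an ample $\qq$-line bundle $\mathcal L$ on it whose generic fiber is symmetric and represents the principal polarization. Let $\beta'$ be a positive curvature form for $\mathcal L$. Over small disks covering a dense Zariski open subset of $\Gamma$, we have $\beta'=\beta+dd^c\phi$ with $\phi$ smooth and bounded. Since $[l]^*\beta=l^2\beta$, the positive measures $l^{-2}(lx)^*\beta'$ converge weakly to $x^*\beta$ on this subset as $l\to\infty$. Thus
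\[ \int x^*\beta\leq\lim_{l\to\infty}l^{-2}\deg_\Gamma(lx)^*\mathcal L=\hat h(D).\qedhere \]
\end{proof}

\begin{prop}
\label{prop:total}
We have $\sum_i n_i\deg G_i\leq g-\frac12$.
\end{prop}
\begin{proof}
By Crofton's formula, $\Omega\wedge\pi^*\eta^{d-1}$ is a multiple of the average of the curves cut out by one hyperplane section of $X$ and $d-1$ hyperplane sections of $B$. For almost all of these curves, every component meets $X_U$. Since $\sum n_i\theta_i=j^*\beta/k$, Proposition \ref{prop:curve} gives
\[ \sum_i n_i\deg G_i\leq\frac1k\deg\pi_*\left(\left(kgK-\tfrac12\pi^*\kappa\right)\cdot K_\epsilon\right)=\deg\left((g-\tfrac12)\kappa+gk\epsilon H_0\right). \]
The right side is at most $(g-\frac12)\deg H=g-\frac12$.
\end{proof}

\paragraph{The energy of a factor.}
The form $\nu_i=\theta_i-\Omega$ has integral zero on each fiber. Solving the Laplace equation on the fibers gives a unique smooth function $\varphi_i$ on $X_U$ with
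\[ (\nu_i+dd^c\varphi_i)|_{X_b}=0 \quad\text{and}\quad \int_{X_b}\varphi_i\,\Omega=0. \]
The \emph{energy} of $A_i$ is the smooth, non-negative function
\[ E_i(b)=\int_{X_b}\varphi_i\,\nu_i=-\int_{X_b}\varphi_i\,dd^c\varphi_i. \]
\begin{prop}
\label{prop:energy}
On $U$, we have $2G_i-dd^cE_i\geq\chi$.
\end{prop}
\begin{proof}
Restrict $\nu_i+dd^c\varphi_i$ to the surface lying over a holomorphic disk in $U$. Its Hermitian matrix has a zero diagonal entry in the fiber direction, so its determinant is non-positive. Hence $\pi_*\left((\nu_i+dd^c\varphi_i)^2\right)\leq0$. On the other hand,
\begin{align*}
\pi_*\left((\nu_i+dd^c\varphi_i)^2\right)&=\pi_*(\nu_i^2)+dd^c\,\pi_*\left(2\varphi_i\nu_i+\varphi_i\,dd^c\varphi_i\right)\\
&=\pi_*(\theta_i^2)-2G_i+\chi+dd^cE_i,
\end{align*}
and $\pi_*(\theta_i^2)\geq0$.
\end{proof}

\section{The minimum principle}
\label{sec:minimum}
In this section, we fix one factor and write $n$, $\theta$, $\nu$, $\varphi$, $E$ and $G$ for the objects attached to it. We also fix real numbers
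\[ a,a'\geq0 \quad\text{and}\quad 0<c<a+a'. \]
Our goal is to subtract the multiple $(ck/n)\lambda_i$ of the Hodge form from $a\chi+a'G$ while keeping a positive current with controlled singularities. We do this by minimizing a functional over all bases of $\ee_i$. The functional is a variant of the Kempf--Ness functional on Chow forms used in \cite{zhang:semistable}.

\paragraph{A functional on bases.}
For $b\in U$ and a basis $\bw=(w_1,\dots,w_n)$ of $\ee_{i,b}$, set
\[ \psi_\bw=\log\Big(1+\sum_l\|w_l\|^2\Big)\geq0. \]
Suppose that $\bw$ depends holomorphically on $b$ and on further parameters. Then, in all the variables,
\begin{equation}
\label{eqn:psh}
\Omega+dd^c\psi_\bw\geq0.
\end{equation}
To see this, take a local frame $e$ of $\omega_{X/B}$ with $\|e\|^2=\exp(-\phi)$, write $w_l=h_le$, and let $\phi'$ be a local potential of $\epsilon\,\pi^*\eta_0$. Both $\phi'$ and $\phi+\phi'$ are psh, and the left side of Equation \ref{eqn:psh} equals $dd^c\log\left(\exp(\phi+\phi')+\exp(\phi')\sum|h_l|^2\right)$.

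Now define
\begin{equation}
\label{eqn:u}
u(b)=\inf_\bw\left(\int_{X_b}\psi_\bw\,(a\Omega+a'\theta)-\frac{ck}n\log\Gram(\bw)\right).
\end{equation}
\begin{prop}
\label{prop:ubounds}
On $U$, we have
\[ -\frac{(c-a')^2}{4(a+a'-c)}\,E-ck\log v\;\leq\;u\;\leq\;C. \]
\end{prop}
\begin{proof}
For an orthonormal basis, $\Gram(\bw)=1$ and $\psi_\bw\leq C$ by Proposition \ref{prop:area}. This gives the upper bound.

Now let $\bw$ be any basis and write $\psi=\psi_\bw$. All integrals below are over $X_b$. A unitary change of basis affects neither $\psi$ nor $\Gram(\bw)$, so we may assume that $w_l=\sqrt{t_l}\,e_l$ with $t_l>0$ and $e_1,\dots,e_n$ orthonormal. Then $\log t_l\leq\psi+\log(\rho/|e_l|^2)$. Integrating against the probability measure $|e_l|^2$ and using Jensen's inequality gives
\[ \log t_l\leq\int\psi\,|e_l|^2+\log v. \]
Summing over $l$ and using Equation \ref{eqn:bergman}, we find
\begin{equation}
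\label{eqn:gram}
\frac kn\log\Gram(\bw)\leq\int\psi\,\theta+k\log v.
\end{equation}

Set $I=\int\psi\,\Omega\geq0$. Since $\psi\geq0$ and $-dd^c\psi\leq\Omega$ on $X_b$, the Dirichlet integral $-\int\psi\,dd^c\psi$ is at most $I$. The Cauchy--Schwarz inequality for the Dirichlet form then gives
\[ \left|\int\psi\,\nu\right|=\left|\int\psi\,dd^c\varphi\right|\leq\sqrt{IE}. \]
By Equation \ref{eqn:gram} and the identity $\theta=\Omega+\nu$, the quantity minimized in Equation \ref{eqn:u} is at least
\[ (a+a'-c)\,I-|c-a'|\sqrt{IE}-ck\log v. \]
Minimizing this quadratic in $\sqrt I$ gives the lower bound.
\end{proof}

\paragraph{Infima over the general linear group.}
The next statement is a case of Kiselman's minimum principle \cite{kiselman}, as extended to reductive groups by Loeb \cite{loeb}. We give a short proof.
\begin{prop}
\label{prop:kiselman}
Let $W\subset\cc^d$ be open. Let $\Phi(b,P)$ be a continuous psh function on $W\times\GL_n(\cc)$ which depends only on $b$ and $P^*P$. If $\Phi_0(b)=\inf_P\Phi(b,P)$ is locally bounded, then it is psh.
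\end{prop}
\begin{proof}
The function $\Phi_0$ is upper semicontinuous, so it suffices to check the sub-mean inequality on a closed linear disk in $W$. Identify the disk with $|z|\leq1$, and let $h>\Phi_0$ be continuous on the circle. By compactness, there is a step function $P(z)$ on the circle with $\Phi(z,P(z))<h(z)$. Since $\GL_n(\cc)$ is connected, we can make $P$ continuous by changing it on short arcs, with an arbitrarily small effect on the mean of $\Phi(z,P(z))$.

Approximate $P^*P$ uniformly by a positive definite trigonometric polynomial. By the matrix Fej\'er--Riesz theorem \cite{rosenblum}, this polynomial equals $Q^*Q$ on the circle, where $Q(z)$ is a matrix polynomial which is invertible on the closed disk. The function $\Phi(z,Q(z))$ is subharmonic, and its value at $0$ is at least $\Phi_0(0)$. Hence $\Phi_0(0)$ is at most the mean of $h$. Now let $h$ decrease to $\Phi_0$.
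\end{proof}

We can now construct the current. Define the \emph{slope} of $A_i$ by
\[ \mu_i=\frac k{n_i}\deg\lambda_i. \]
\begin{thm}
\label{thm:current}
The closed current
\[ M=a\chi+a'G+dd^cu-\frac{ck}n\lambda_i \]
is positive on $U$. Its local psh potentials differ from $u$ by smooth functions, and
\[ \deg M\leq a+a'\deg G-c\mu_i. \]
\end{thm}
\begin{proof}
Set $\xi=a\Omega+a'\theta$ and $T=\pi_*(\Omega\wedge\xi)=a\chi+a'G$. On a ball $W\subset U$, choose a potential $\phi$ of $T$ and a holomorphic frame $\bw$ of $\ee_i$. Define
\[ \Phi(b,P)=\phi(b)+\int_{X_b}\psi_{P\bw}\,\xi-\frac{ck}n\log|\det P|^2. \]
This function is smooth and depends only on $b$ and $P^*P$. By Equation \ref{eqn:psh},
\[ dd^c\Phi=\pi_*\left((\Omega+dd^c\psi_{P\bw})\wedge\xi\right)\geq0. \]
Since $\Gram(P\bw)=|\det P|^2\Gram(\bw)$, we have
\[ \inf_P\Phi=\phi+u+\frac{ck}n\log\Gram(\bw). \]
This is a potential for $M$, and it is psh by Propositions \ref{prop:ubounds} and \ref{prop:kiselman}.

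Since $\lambda_i\geq0$, the function $\phi+u$ is also psh. The form $T$ has finite degree by Proposition \ref{prop:total}, and $u$ is bounded above. Proposition \ref{prop:mass} and Equation \ref{eqn:chi} therefore give
\[ \deg M+c\mu_i=\deg(T+dd^cu)\leq\deg T\leq a+a'\deg G.\qedhere \]
\end{proof}

\section{Nef classes on a fibration}
\label{sec:fibrations}
In this section, we show that a nef class which dominates $H$ on the fibers of a morphism cannot have degree much less than one, provided that the fibers have small codimension. We first treat divisor classes, and then pass to currents by regularization.

\paragraph{Okounkov bodies.}
Let $V$ be a smooth projective variety of dimension $d$. An ordered system of local parameters at a point defines a lexicographic valuation $\operatorname{val}$ on non-zero sections of line bundles, with values in $\mathbb N^d$. The \emph{Okounkov body} $\Delta(D)\subset\rr^d$ of a big divisor $D$ is the closure of the set of points $\operatorname{val}(\sigma)/l$ with $0\neq\sigma\in H^0(V,lD)$. These bodies are homogeneous in $D$ and satisfy $\Delta(D)+\Delta(D')\subset\Delta(D+D')$. If $D$ is also nef, then $\Delta(D)$ has volume $D^d/d!$ \cite{lm}. Okounkov bodies are used to prove other intersection inequalities in \cite{jl}.
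\begin{prop}
\label{prop:fibnef}
Let $f:V\to Y$ be a surjective morphism with connected fibers onto a smooth projective variety of dimension $N<d$, and let $F$ be the fiber over a regular value. Let $L$ be a nef and big $\qq$-divisor and $D$ a nef $\rr$-divisor on $V$. If $(D-L)|_F$ is pseudoeffective, then
\[ D\cdot L^{d-1}\geq\left(1-\frac Nd\right)L^d. \]
\end{prop}
\begin{proof}
After adding a small ample class to $D$, we may assume that $D$ is rational and ample and that $(D-L)|_F$ is big. Multiply $D$ and $L$ by a common, sufficiently divisible integer. Then both are integral, $(D-L)|_F$ has a non-zero section $\sigma_0$, and $H^0(V,lD)\to H^0(F,lD)$ is onto for every $l\geq1$.

Choose a point of $F$ at which $\sigma_0\neq0$. Take local parameters $y_1,\dots,y_N,z_1,\dots,z_{d-N}$ there, in this order, with the $y_j$ pulled back from $Y$. Let $\pr:\rr^d\to\rr^d$ set the first $N$ coordinates to zero. We claim that
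\begin{equation}
\label{eqn:proj}
\pr(\Delta(L))\subset\Delta(D).
\end{equation}
Let $\sigma$ be a non-zero section of $lL$. The $y_j$ are defined on a neighborhood of the whole of $F$. So we can divide $\sigma$ by the largest possible power of $y_1$, restrict to $y_1=0$, and repeat with $y_2,\dots,y_N$. The result is a non-zero section $\overline\sigma$ of $lL|_F$. The product $\sigma_0^l\,\overline\sigma$ extends to a section of $lD$ on $V$, whose valuation is $\pr(\operatorname{val}(\sigma))$. This proves the claim.

By Equation \ref{eqn:proj}, for rational $t>0$ the body $\Delta(L+tD)$ contains the image of $\Delta(L)$ under the linear map $1+t\pr$. Comparing volumes gives
\[ (L+tD)^d\geq(1+t)^{d-N}L^d. \]
The two sides agree at $t=0$, and the proposition follows by comparing their derivatives there.
\end{proof}

\paragraph{Currents.}
We return to the variety $B$. Demailly's regularization theorem \cite{demailly:reg} says the following. Let $\alpha+dd^c\phi$ be a closed positive current on $B$, with $\alpha$ smooth, and let $t>0$. Then there is a quasi-psh function $\phi'\geq\phi$ with analytic singularities such that $\alpha+t\eta+dd^c\phi'\geq0$.
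\begin{prop}
\label{prop:fibcurrent}
Let $M$ be a closed positive $(1,1)$-current on $U$ of finite degree with locally bounded potentials. Suppose that $h$ is a function on $U$ such that:
\begin{enumerate}
\item $h\leq C+C\log\log(1/|s|)$;
\item the sum of $h$ and any local psh potential of $M$ is smooth; and
\item the smooth form $M+dd^ch-\eta$ is semipositive on the fibers of $f_i$.
\end{enumerate}
Then $\deg M\geq1-N_i/d$.
\end{prop}
\begin{proof}
We may assume that $N_i<d$. Write $\widetilde M=\alpha+dd^c\phi$, fix $t>0$, and choose $\phi'$ as above. Its singularities lie in $B\setminus U$. Resolve them by a projective modification $p:V\to B$ which is an isomorphism over $U$. Then
\[ p^*(\alpha+t\eta+dd^c\phi')=[R]+T, \]
where $R$ is an effective $\rr$-divisor lying over $B\setminus U$ and $T$ is a closed positive current with bounded potentials. The class $\gamma$ of $T$ is therefore nef. With $L=p^*H$, we have
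\begin{equation}
\label{eqn:gamma}
\gamma\cdot L^{d-1}\leq(\deg M+t)H^d.
\end{equation}
Since $\phi\leq\phi'$, the current $p^*(\widetilde M+t\eta)-[R]$ is positive. It has class $\gamma$ and equals $M+t\eta$ on $U$. Write it as $\gamma_0+dd^c\phi_1$, with $\gamma_0$ smooth and $\phi_1$ quasi-psh, hence bounded above.

Let $F$ be a general fiber of $f_i\circ p$, and let $\alpha_s$ be the curvature of the metric on the line bundle of which $s$ is a section. For $t'>0$, consider the function
\[ \phi_2=\phi_1+h+t'\log|s|^2 \]
on $F\cap U$. By (1) and (2), it is smooth and bounded above. By (3), it satisfies
\[ (\gamma_0-p^*\eta+t'p^*\alpha_s)|_F+dd^c\phi_2\geq0. \]
So $\phi_2$ extends across $F\setminus U$ with the same inequality. Letting $t'\to0$, we see that $(\gamma-L)|_F$ is a pseudoeffective $(1,1)$-class.

Numerical and homological equivalence agree for one-cycles with rational coefficients. Hence there is an $\rr$-divisor $D$ on $V$ which has the same degree as $\gamma$ on every curve. This divisor is nef, and $D\cdot L^{d-1}=\gamma\cdot L^{d-1}$. The restriction $(D-L)|_F$ has non-negative degree on all movable curves in $F$, so it is pseudoeffective \cite{bdpp}. Proposition \ref{prop:fibnef} and Equation \ref{eqn:gamma} give $\deg M+t\geq1-N_i/d$. Now let $t\to0$.
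\end{proof}

\section{Variation of isogeny factors}
\label{sec:variation}
In this section, we prove the results stated in Section \ref{sec:intro}. They all follow from an upper bound for the slope of a single factor.
\begin{thm}
\label{thm:slope}
Each factor satisfies $\mu_i\leq1$ and, for $0<r<1$,
\begin{equation}
\label{eqn:slope}
2r\mu_i\leq\frac{N_i}d+r^2(2\deg G_i-1).
\end{equation}
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:current} with $a=1$, $a'=0$ and $c<1$. Since $\deg M\geq0$, we obtain $c\mu_i\leq1$. Letting $c\to1$ gives $\mu_i\leq1$.

Next apply Theorem \ref{thm:current} with
\[ a=1-r^2,\qquad a'=2r^2,\qquad c=2r. \]
Here $a+a'-c=(1-r)^2$ and $c-a'=2r(1-r)$, so Proposition \ref{prop:ubounds} reads
\[ u\geq-r^2E_i-2rk\log v. \]
Set $h=-u-r^2E_i-\phi_0$, with $\phi_0$ as in Equation \ref{eqn:chi}. We check the three conditions of Proposition \ref{prop:fibcurrent}. The first holds by the inequality above and Proposition \ref{prop:area}. The second holds because the potentials of $M$ differ from $u$ by smooth functions. For the third, we compute
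\[ M+dd^ch-\eta=r^2\left(2G_i-dd^cE_i-\chi\right)-\frac{2rk}{n_i}\lambda_i. \]
The first term on the right is semipositive by Proposition \ref{prop:energy}, and the second vanishes on the fibers of $f_i$ by Proposition \ref{prop:hodge}. We conclude that
\[ 1-\frac{N_i}d\leq\deg M\leq1-r^2+2r^2\deg G_i-2r\mu_i.\qedhere \]
\end{proof}

\paragraph{Summing over the factors.}
By Proposition \ref{prop:hodge}, $\sum n_i\mu_i=k\deg\lambda$. Recall that degrees depend on $\epsilon$, and that $H\to\kappa$ as $\epsilon\to0$. Thus
\begin{equation}
\label{eqn:noether}
\lim_{\epsilon\to0}\sum_in_i\mu_i=\frac{g-1}6\left(1+\frac{\delta\cdot\kappa^{d-1}}{\kappa^d}\right)\geq\frac{g-1}6.
\end{equation}
If $\overline Z$ meets the boundary, then $\delta$ comes from a non-zero effective $\qq$-Cartier divisor on $\overline Z$. Since $\kappa$ is ample on $\overline Z$, the inequality is then strict.

\begin{proof}[Proof of Theorem \ref{thm:main}]
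Multiply Equation \ref{eqn:slope} by $n_i$ and sum over $i$. Since $\sum n_i=g$, Proposition \ref{prop:total} gives
\[ 2r\sum_in_i\mu_i\leq\frac1d\sum_in_iN_i+r^2(g-1). \]
Take $r=1/6$ and let $\epsilon\to0$. By Equation \ref{eqn:noether},
\[ \frac1d\sum_in_iN_i\geq\frac{g-1}{18}-\frac{g-1}{36}=\frac{g-1}{36}, \]
with strict inequality if $\overline Z$ meets the boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:xiao}]
The case $r=0$ follows from the case $r>0$ by taking a limit, so assume $r>0$. Let $q$ be the total dimension of the factors with $N_i\leq r^2d$. For these factors, Equation \ref{eqn:slope} gives $\mu_i\leq r\deg G_i$. For the others, we use $\mu_i\leq1$. Since every $\deg G_i$ is non-negative, Proposition \ref{prop:total} gives
\[ \sum_in_i\mu_i\leq rg+(g-q). \]
By Equation \ref{eqn:noether}, $q\leq g-(g-1)/6+rg$.
\end{proof}

\paragraph{Bounds independent of the genus.}
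It remains to apply Theorem \ref{thm:main} to a splitting into simple factors.
\begin{proof}[Proof of Corollary \ref{cor:simple}]
Theorem \ref{thm:main} gives $(g-1)d\leq36Ng$, that is,
\begin{equation}
\label{eqn:dg}
d-36N\leq d/g.
\end{equation}
Since $d\leq3g-3$, the left side is an integer less than $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
By Torelli's theorem, $d\leq\sum N_i\leq g$. If $d<g$, then Equation \ref{eqn:dg} with $N=1$ gives $d\leq36$. If $d=g$, then every simple factor is a non-constant elliptic curve. Its $j$-invariant has a pole on $B$, so $\overline Z$ meets the boundary. The inequality in Equation \ref{eqn:dg} is then strict, and again $d\leq36$.
\end{proof}

\section{Abelian covers of the line}
\label{sec:examples}
We finish with standard examples which show that our bounds have the correct order of growth.

Fix $l\geq3$ and choose distinct points $t_\alpha\in\cc$ indexed by the non-zero vectors $\alpha\in\ff_2^l$. These vectors sum to zero, so there is a connected Galois cover of $\mathbb P^1$ with group $\ff_2^l$, branched only at the $t_\alpha$, with monodromy $\alpha$ at $t_\alpha$. Let $Z_l\subset\M_g$ be the closure of the locus of these covers.
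\begin{prop}
\label{prop:examples}
The variety $Z_l$ has dimension $d=2^l-4$. Its generic Jacobian splits into $2^l-1$ factors, each of dimension $2^{l-2}-1$ and variation $N=2^{l-1}-3$. In particular, $d=2N+2$.
\end{prop}
\begin{proof}
The branch points have $2^l-4$ moduli. A curve of genus at least two has finitely many automorphisms, so it arises from finitely many configurations up to M\"obius transformations. This gives the dimension. Decomposing under the Galois group, the Jacobian is isogenous to the product of the Jacobians of the curves
\[ y^2=\prod_{f(\alpha)=1}(x-t_\alpha), \]
where $f$ runs over the non-zero linear forms on $\ff_2^l$. Each is a double cover of the line branched at $2^{l-1}$ general points.
\end{proof}

\begin{table}[h]
\centering
\begin{tabular}{cccccc}
\toprule
$l$ & $g$ & $d$ & Factors & $\dim A_i$ & $\var(A_i)$\\
\midrule
$3$ & $7$ & $4$ & $7$ & $1$ & $1$\\
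$4$ & $45$ & $12$ & $15$ & $3$ & $5$\\
$5$ & $217$ & $28$ & $31$ & $7$ & $13$\\
\bottomrule
\end{tabular}
\caption{The first three families $Z_l$. The family $Z_3$ is the one studied in \cite{hidalgo}. It shows that the constant $1/36$ in Theorem \ref{thm:main} cannot be raised above $7/24$.}
\end{table}

\begin{rmk}
Characteristic zero is essential. In characteristic two, the curves $y^2+y=xR(x)$ with $R$ an additive polynomial are supersingular \cite{vv}. Their Jacobians are isogenous to powers of a fixed elliptic curve, and their number of moduli is unbounded as $\deg R$ grows.
\end{rmk}

\end{document}
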